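\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{The Burgess Bound for the Symmetric Square Off-Centre,\\ Uniformly in the Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bw}{\mathbf{w}}

\begin{document}
\maketitle

\begin{abstract}
For a holomorphic or Maass newform $f$ of squarefree level $q$ and trivial nebentypus, and for $t\geq 1$, we show that
$$L\left(\tfrac12+it,\sym f\right)\ll (qt)^\epsilon\left(q^{1/2}t^{1/2}+q^{7/16}t^{9/16}\right).$$
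The exponent of $t$ is that of Weyl when $t\leq q$, and that of Burgess when $f$ is fixed. The exponent of the level never exceeds the convex one.
\end{abstract}

\section{Introduction}

Let $q\geq1$ be squarefree. Let $f$ be a cuspidal newform on $\Gamma_0(q)$, either holomorphic of weight $k$ or Maass of eigenvalue $1/4+r_f^2$, with normalised Hecke eigenvalues $\lambda(n)$. For $\Re(s)>1$ put
$$L(s,\sym f)=\zeta^{(q)}(2s)\sum_{n\geq1}\frac{\lambda(n^2)}{n^s},$$
where the superscript removes the Euler factors at the primes dividing $q$. By \cite{Sh,GJ} there is a product $L_\infty(s)$ of three gamma factors such that $q^sL_\infty(s)L(s,\sym f)$ is entire and invariant under $s\mapsto1-s$. For $t\geq1$ the analytic conductor at $1/2+it$ is therefore of size $q^2t^3$, and convexity gives
$$L\left(\tfrac12+it,\sym f\right)\ll q^{1/2+\epsilon}t^{3/4+\epsilon}.$$
Here and below, implied constants may depend on $\epsilon$ and on an upper bound for $k$ or $|r_f|$.

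For holomorphic $f$ of prime level, Dasaratharaman and Munshi \cite{DM} replaced the right hand side by $q^{1/2+\epsilon}t^{2/3+\epsilon}$. We improve this as follows.

\begin{thm}\label{thm1}
For every $\epsilon>0$ and $t\geq1$,
$$L\left(\tfrac12+it,\sym f\right)\ll (qt)^{1/2+\epsilon}\left(1+\frac tq\right)^{1/16}.$$
\end{thm}

In particular the bound $q^{1/2+\epsilon}t^{9/16+\epsilon}$ always holds, and $(qt)^{1/2+\epsilon}$ holds for $t\leq q$. The factor $t^{9/16}=(t^3)^{3/16}$ is of Burgess strength, and $t^{1/2}=(t^3)^{1/6}$ is of Weyl strength.

The theorem also improves the known bounds for a fixed form. For Maass forms of level one, Li \cite{Li} obtained the exponent $11/16$ from a first moment of $GL(3)\times GL(2)$ $L$-functions. This was lowered to $2/3$ by McKee, Sun and Ye \cite{MSY}, to $5/8$ by Nunes \cite{Nu}, and to $3/5$ by Lin, Nunes and Qi \cite{LNQ}. After work of Pal \cite{Pal}, Dasgupta, Leung and Young \cite{DLY} reached
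$$L\left(\tfrac12+it,\sym f\right)\ll_f t^{4/7+\epsilon},$$
the best bound that we know of. We have $4/7=0.5714\ldots$ and $9/16=0.5625$. None of these earlier bounds is uniform in the level. For forms on $SL_3(\Z)$ that need not be self-dual, Munshi \cite{Mu} obtained $11/16$, and Aggarwal, Leung and Munshi \cite{ALM} obtained $5/8$. For the level aspect see Iwaniec and Michel \cite{IM}, and Mitra \cite{Mi} for certain forms with nebentypus.

Our starting point is due to Nelson \cite{N1,N2}. He bounds integrals of Shimura type by an amplified $L^2$-norm of $f\bar\theta$, and uses the fact that $|\theta|^2$ is orthogonal to cusp forms. We do this with test vectors that depend on $t$, in the spirit of \cite{BR,MV}, and with a long amplifier \cite{DFI} made of Hecke operators of half-integral weight. The resulting identity \eqref{Mformula} is a relative of the Motohashi type formulae in \cite{Pe,GHLN}. The new point is that the dual side is a bilinear form in Kloosterman sums whose moduli are the variables of the amplifier, so the amplifier itself supplies cancellation. We estimate this form by the method of \cite{DLY}.

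One would like to have $(qt)^{1/2+\epsilon}$ for all $q$ and $t$. We have not proved this for $t>q$, and the missing estimate is stated at the end of the paper. For bounded $t$, Theorem \ref{thm1} is only the convexity bound.

\section{Tools and Outline}

We will prove a mean value estimate with two free parameters.

\begin{thm}\label{thm2}
Fix $B\geq1$. Let $t$ be large in terms of $B$, and suppose that
$$q\leq t^B,\qquad 1\leq U\leq t^{1/2},\qquad t^{1/4}\leq P\leq t/U.$$
Then
$$\int\limits_{|\tau-t|\leq(\log t)^{-2}}\left|L\left(\tfrac12+i\tau,\sym f\right)\right|^2d\tau\ll_B t^\epsilon\left(\frac{qt^2}{UP}+qU^{3/2}P+\frac{q^{1/2}t^{3/2}}{U^{3/4}}\right).$$
\end{thm}

To deduce Theorem \ref{thm1}, take $U=\max(1,(t/q)^{1/2})$ and $P=tU^{-5/4}$. These are admissible, and each of the three terms is at most $qtU^{1/4}$. Write $L(s)=L(s,\sym f)$ and $T=1+|t|$. Adding $O(\log^2t)$ intervals gives
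\begin{equation}\label{unit}
\int_t^{t+1}|L(\tfrac12+i\tau)|^2d\tau\ll(qT)^{1+\epsilon}(1+T/q)^{1/8}.
\end{equation}
If $t$ is bounded or $q>T^B$, with $B=1/\epsilon$, then \eqref{unit} follows from convexity. By conjugation it holds for all real $t$.

Now integrate $L(1/2+it+z)e^{z^2}/z$ over the lines $\Re z=\pm\epsilon$, and use the functional equation on the left line. This bounds $L(1/2+it)$ by an average of values $L(1/2+\epsilon+i\tau)$. For each of these, integrate $L(1/2+\epsilon+i\tau+z)e^{z^2}/z$ over $\Re z=1$ and $\Re z=-\epsilon$. We get
$$L(\tfrac12+it)\ll(qT)^{3\epsilon}\left(1+\int_\R|L(\tfrac12+it+iy)|e^{-|y|}dy\right),$$
and Theorem \ref{thm1} follows from \eqref{unit}.

From now on we assume the hypotheses of Theorem \ref{thm2}. The letter $A$ denotes an arbitrarily large constant. Implied constants may also depend on $A$, on $B$, and on the number of derivatives taken. We write $e(x)=e^{2\pi ix}$ and $\Kl(n;m)=m^{-1/2}S(n,1;m)$.

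\subsection{Outline}

This sketch ignores factors $t^\epsilon$. We form $F=\Phi\bar\theta$, where $\Phi$ lies in the representation generated by $f$ and $\theta$ is a theta function, both of norm about one. They are chosen so that $F$ is spread over about $qt^2/U$ forms of half-integral weight. The Eisenstein series at height $t$ contributes $|L(1/2+it)|^2U/(qt^2)$ to $\|F\|^2$. An amplifier over the primes of size $P$ saves a factor $P$, which explains the first term in Theorem \ref{thm2}.

In return we must sum the Hecke correlations $M(m)$ of $F$ over $m\asymp P^2$. Poisson summation for the product of two theta functions gives, roughly,
$$M(m)\approx\frac{\lambda(m^2)}{\sqrt m}+\frac1{qmU^{3/2}}\sum_{n\asymp X}\lambda(n)^2\,\Kl(\overline{4q}n;m)\,e\left(c\Big(\frac{t^2n}{qm^2}\Big)^{1/4}\right),$$
where $c$ is a constant and $X=qP^4U^4/t^2$. Estimated trivially, the sum over $n$ would contribute $qU^{3/2}P^2$ to Theorem \ref{thm2}.

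Instead we apply Cauchy's inequality in $n$ with $m$ inside. The diagonal saves $P$ and gives the second term. Off the diagonal, Poisson summation and reciprocity leave a function of $m/m'$ alone. Multiplicative characters separate the variables, and this gives the third term. For $q=1$ the choice is $U=t^{1/2}$ and $P=t^{3/8}$.

\subsection{Hecke Eigenvalues}

We put $\lambda(p^i)=0$ for $i<0$.

\begin{lem}\label{hecke}
For $i\geq0$ we have $|\lambda(p^i)|\leq(i+1)p^{7i/64}$, and $\lambda(p^i)^2=p^{-i}$ if $p\mid q$. In the Maass case $|\Im r_f|\leq7/64$. Moreover $L(1,\sym f)\ll q^\epsilon$, and
$$\sum_{n\leq X}\lambda(n)^4\ll X(qX)^\epsilon\qquad(X\geq1).$$
\end{lem}

\begin{proof}
The pointwise statements come from newform theory, Deligne's theorem and \cite{KS}. Let $\lambda_2(n)$ be the coefficients of $L(s,\sym f)$. The bounds of \cite{XLi} at the edge of the critical strip, applied to $\sym f$ and $\sym f\times\sym f$, give $L(1,\sym f)\ll q^\epsilon$ and $\sum_{n\leq X}\lambda_2(n)^2\ll X(qX)^\epsilon$. Finally $\lambda(n)^2\leq\sum_{d\mid n}|\lambda_2(d)|$.
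\end{proof}

\subsection{Whittaker Functions}

Let $\psi=\prod\psi_v$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e(x)$. We use Lebesgue measure on $\R$ and give $\Z_p$ volume one. Inner products are taken over $\SL_2(\Q)\backslash\SL_2(\A)$ with the Tamagawa measure, which has mass one. Right translation is denoted by $R$. Put
$$\bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\ba(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
\bh(y)=\begin{pmatrix}y&0\\0&1/y\end{pmatrix},\quad
\bw=\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
and let $\bar\bn(u)=\bw^{-1}\bn(-u)\bw$ be the transpose of $\bn(u)$.

We recall some facts about the Kirillov model (see \cite{CPS} and \cite[\S2.2]{MV}). For each $W\in C_c^\infty(0,\infty)$, the representation generated by $f$ contains a smooth, rapidly decreasing vector
$$\Phi(g)=\sum_{\nu\in\Q^\times}\prod_vW_v(\ba(\nu)g_v),$$
which is the newvector at every prime and satisfies
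$$W_\infty(\ba(y))=W(y),\qquad W_p(\ba(y))=|y|_p^{1/2}\lambda(p^{\ord_py}).$$
The Rankin--Selberg formula for the norm and Lemma \ref{hecke} give
\begin{equation}\label{norm}
\|\Phi\|^2\ll q^\epsilon\int_0^\infty|W(y)|^2\frac{dy}y .
\end{equation}
Also $W_\infty(\ba(y)g)\ll_W|y|^{3/8}$, locally uniformly in $g$. The Weyl element acts by
\begin{equation}\label{weyl}
W_\infty(\ba(y)\bw g)=\int_{\R^\times}|yx|^{1/4}\mathcal B_{\mathrm{sgn}(yx)}\big(4\pi\sqrt{|yx|}\big)W_\infty(\ba(x)g)\frac{dx}{|x|}.
\end{equation}
Here, with $\mu=k-1$ or $\mu=2ir_f$,
$$\mathcal B_+(z)=\sqrt{\pi z}\,\Re\big(ie^{i\pi\mu/2}H^{(1)}_\mu(z)\big),\qquad
\mathcal B_-(z)=\pm2\cos(\pi\mu/2)\sqrt{z/\pi}\,K_\mu(z).$$
These are the usual Voronoi kernels, renormalised. Both are real.

\begin{lem}\label{bessel}
There are $\Omega,\Omega_-\in C^\infty(\R)$, with $\Omega(-y)=\overline{\Omega(y)}$ and $\Omega_-$ even, such that for $z>0$
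$$\mathcal B_+(z)=2\Re\big(e^{iz+i\pi/4}\Omega(1/z)\big),\qquad\mathcal B_-(z)=\Omega_-(1/z).$$
They satisfy $\Omega^{(j)}(y)\ll(1+|y|)^{-1/4-j}$ and $\Omega_-^{(j)}(y)\ll(1+|y|)^{-1/4-j}e^{-1/(2|y|)}$.
\end{lem}

\begin{proof}
For $z\geq1$ let $\Omega(1/z)=\frac12\sqrt{\pi z}\,e^{-iz+i\pi/4+i\pi\mu/2}H_\mu^{(1)}(z)$. Hankel's expansion of this function may be differentiated. It is a series in $i/z$ with real coefficients, because $\mu^2$ is real. Hence the extension $\Omega(-y)=\overline{\Omega(y)}$ is smooth at $0$.

For $z\leq2$ let $\Omega(1/z)=\frac12e^{-iz-i\pi/4}\mathcal B_+(z)$. In this range the power series give $(z\partial_z)^j\mathcal B_\pm(z)\ll z^{1/4}$. Indeed $|\Re\mu|\leq7/32$ for Maass forms, while for holomorphic forms $\mathcal B_-=0$ and $\mathcal B_+$ is a multiple of $\sqrt zJ_{k-1}(z)$. We join the two definitions by a partition of unity. The remaining claims follow from the exponential decay of $K_\mu$.
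\end{proof}

\subsection{Theta Functions and Eisenstein Series}

Let $\Mp$ be the metaplectic extension of $\SL_2$ by the unit circle, and let $\omega$ be its Weil representation (see \cite{Ge}). At each place we lift $\bn(b)$, $\bh(y)$ and $\bw$ so that
$$\omega(\bn(b))\phi(x)=\psi_v(bx^2)\phi(x),\qquad\omega(\bh(y))\phi(x)=|y|^{1/2}\phi(xy),$$
$$\omega(\bw)\phi(x)=|2|^{1/2}\int\phi(y)\psi_v(-2xy)\,dy.$$
Let $\phi_p$ be the characteristic function of $\Z_p$. For odd $p$, the group $K_p=\SL_2(\Z_p)$ lifts so as to fix $\phi_p$. The group $\SL_2(\Q)$ lifts so that
$$\theta_\phi(g)=\sum_{x\in\Q}\omega(g)\phi(x)$$
is left invariant. If $\phi=\phi_\infty\otimes\bigotimes_p\phi_p$, then the restriction of $\theta_\phi$ to $\Mp(\R)$ transforms under $\Gamma_0(4)$ by the theta multiplier.

\begin{lem}\label{eis}
Let $G$ be a smooth, rapidly decreasing automorphic function of half-integral weight on $\Gamma_0(4q)$, with a unitary multiplier that is trivial on translations. We normalise it so that $|G|$ is invariant, and put $G_0(y)=\int_0^1G(x+iy)dx$. Then
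$$\widetilde G(s)=\int_0^\infty G_0(y^2)y^{s-3/2}\frac{dy}y$$
continues meromorphically from $\Re s>3/2$, and with an absolute implied constant
$$\int_\R|\widetilde G(\tfrac12+i\tau)|^2d\tau\ll\int_{\Gamma_0(4q)\backslash\mathbb H}|G|^2\frac{dx\,dy}{y^2}.$$
\end{lem}

\begin{proof}
By unfolding, $2\widetilde G(s)$ is the inner product of $G$ with the Eisenstein series of the cusp $\infty$ at $\bar s/2+1/4$. The inequality follows by discarding all other terms in Parseval's formula \cite{Ro}.
\end{proof}

\subsection{Stationary Phase and the Large Sieve}

\begin{lem}\label{phase}
(1) Let $\varphi$ be a smooth real phase, depending smoothly on a parameter in a compact set. Let $g$ be supported in a fixed compact subset of $\R^d$, with all derivatives $O(1)$. If every critical point of $\varphi$ in that subset is non-degenerate, then $\int ge^{iY\varphi}\ll Y^{-d/2}$ for $Y\geq1$.

(2) Let $g(u,z)$ be supported in $1/2\leq u\leq2$, and suppose that $\partial_u^i(z\partial_z)^jg\ll N(z)$ for all $i,j$. Then for $z\geq1$
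$$(z\partial_z)^j\left(e^{-iz}\int g(u,z)e^{iz(u+1/u)/2}du\right)\ll z^{-1/2}N(z).$$
\end{lem}

\begin{proof}
For (1) see \cite[\S7.7]{Ho}. In (2), the substitution $y=u^{1/2}-u^{-1/2}$ turns the exponential into $e^{izy^2/2}$. On this function $z\partial_z$ acts as $\frac12y\partial_y$. Integrate by parts and use (1).
\end{proof}

\begin{lem}[Gallagher]\label{sieve}
For $Y\geq1$ and complex numbers $a_m$,
$$\sum_{\chi\bmod c}\int_{-Y}^Y\Big|\sum_{m\leq N}a_m\chi(m)m^{iw}\Big|^2dw\ll(cY+N)\sum_{m\leq N}|a_m|^2.$$
\end{lem}

\begin{proof}
See \cite[Theorem 2]{Ga}.
\end{proof}

\section{Amplification and Summation Formulae}

Fix a smooth even function $0\leq V\leq1$ that is supported in $[-1/2,1/2]$ and equals $1$ on $[-1/4,1/4]$. We choose
$$W(x^2)=U^{1/2}V(U(x-1))\quad(x>0),\qquad\phi_\infty(x)=t^{1/4}e^{itx}V(t^{1/2}(x-1)).$$
Put $\phi=\phi_\infty\otimes\bigotimes_p\phi_p$ and $F=\Phi\overline{\theta_\phi}$. We have $\|\phi_\infty\|_2\ll1$, and $\|\Phi\|\ll t^\epsilon$ by \eqref{norm}.

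\subsection{The Amplifier}

Let $\mathcal P$ be the set of primes $\ell\in[P,2P]$ that do not divide $2q$. For $\ell\in\mathcal P$, let $h_\ell$ be the element $\bh(\ell)$ at the place $\ell$, and define
$$T_\ell=(\ell+1)\int_{K_\ell}R(\kappa h_\ell)\,d\kappa,$$
where $K_\ell$ has volume one. Every $\gamma\in K_\ell h_\ell K_\ell$ satisfies $\langle\omega(\gamma)\phi_\ell,\phi_\ell\rangle=\ell^{-1/2}$, and this determines $\gamma$ from its image in $\SL_2$. Hence $T_\ell F=\ell^{-1}\sum_\gamma R(\gamma)F$, where $\gamma$ runs over the $\ell^2+\ell$ elements
\begin{equation}\label{cosets}
\bn(b)h_\ell\quad(b\bmod\ell^2),\qquad\zeta_b\bn(b/\ell)\quad(0<b<\ell),\qquad h_\ell^{-1}.
\end{equation}
The scalar $\zeta_b$ is determined by $\zeta_b\int_{\Z_\ell}\psi_\ell(bx^2/\ell)dx=\ell^{-1/2}$. The integral is a quadratic Gauss sum, so $\zeta_b=\zeta_1(\frac b\ell)$ and $\sum_b\zeta_b=0$. We set
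$$F^\sharp=\sum_{\ell\in\mathcal P}c_\ell T_\ell F,\qquad c_\ell=\cos(t\log\ell).$$

\begin{lem}\label{lower}
The integral in Theorem \ref{thm2} is $\ll t^\epsilon\dfrac{qt^2}{UP^2}\|F^\sharp\|^2$.
\end{lem}

\begin{proof}
The constant term of $F$ at $g\in\Mp(\R)$ is
$$\sum_{x\in\Q^\times}C(x)W_\infty(\ba(x^2)g)\overline{\omega(g)\phi_\infty(x)},$$
where $C(x)=\prod_pW_p(\ba(x^2))\phi_p(x)$. This equals $\lambda(x^2)/|x|$ for $x\in\Z$, and $0$ otherwise. The three kinds of elements in \eqref{cosets} replace $C(x)$ by $\ell^{-1/2}C(\ell x)$, $\bar\zeta_bC(x)$ and $\ell^{1/2}C(x/\ell)$ respectively. So $T_\ell$ replaces it by $\ell^{1/2}C(\ell x)+\ell^{-1/2}C(x/\ell)$. For large $\Re s$, the constant term $F_0^\sharp$ of $F^\sharp$ therefore satisfies
\begin{equation}\label{mellin}
\int_0^\infty F^\sharp_0(\bh(y)g)y^{s-3/2}\frac{dy}y=\frac{L(s)}{\zeta^{(q)}(2s)}\,\mathcal E(s)\,\Psi(g,s),
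\end{equation}
where $\mathcal E(s)=\sum_\ell c_\ell(\ell^{s-1/2}+\ell^{1/2-s})$ and
$$\Psi(g,s)=\int_\R W_\infty(\ba(x^2)g)\overline{\omega(g)\phi_\infty(x)}\,|x|^{s-2}dx.$$
The last integral is holomorphic for $\Re s>1/4$.

Restrict $F^\sharp$ to $\Mp(\R)$, decompose it into weights, and add the inequalities of Lemma \ref{eis}. The index of $\Gamma_0(4q)$ is $O(q^{1+\epsilon})$. Writing $s=1/2+i\tau$, we get from \eqref{mellin} and Parseval's formula on $SO(2)$ that
\begin{equation}\label{besselineq}
\int_\R\left|\frac{L(s)\mathcal E(s)}{\zeta^{(q)}(2s)}\right|^2\int_{SO(2)}|\Psi(\kappa,s)|^2d\kappa\,d\tau\ll q^{1+\epsilon}\|F^\sharp\|^2.
\end{equation}
Now let $|\tau-t|\leq(\log t)^{-2}$. Then $\zeta^{(q)}(2s)\ll t^\epsilon$, and
$$\mathcal E(s)=\sum_{\ell\in\mathcal P}\big(1+\cos(2t\log\ell)\big)+O\left(\frac{|\mathcal P|}{\log t}\right).$$
The terms are non-negative, and only $O(\log t)$ primes divide $q$. Since $P\geq t^{1/4}$, the Vinogradov--Korobov zero-free region \cite[Chapter 8]{IK} gives $\sum_n\Lambda(n)n^{2it}V(n/P-3/2)=o(P)$. Hence $\mathcal E(s)\gg P/\log P$.

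It remains to show that the inner integral in \eqref{besselineq} is $\gg U/t^2$. We have $|\Psi(\bn(b)\bh(y)g,s)|=y|\Psi(g,s)|$ for $y>0$. By the Iwasawa decomposition, the inner integral is thus a constant multiple of $\int_\R|\Psi(\bar\bn(u),s)|^2du$. So it suffices to prove, for a small constant $\eta>0$, that
\begin{equation}\label{Psilower}
|\Psi(\bar\bn(u),s)|\gg U^{1/2}t^{-1/4}\qquad(|u|\leq\eta t^{-3/2}).
\end{equation}
For $u=0$ put $x=1+yt^{-1/2}$ with $|y|\leq1/2$. The phase of the integrand is $\tau\log x-tx=-t-y^2/2+O(t^{-1/2})$, and both cutoffs equal $1$ for $|y|\leq1/4$. This gives \eqref{Psilower} for $u=0$.

Up to a scalar of modulus one, $\omega(\bar\bn(u))$ multiplies the frequency $e^{i\xi x}$ by $e^{-iu\xi^2/8\pi}$. At $\xi=t+t^{1/2}\xi'$ we have $u\xi^2=ut^2+2ut^{3/2}\xi'+ut\xi'^2$. Hence, again up to such a scalar,
$$\omega(\bar\bn(u))\phi_\infty(x)=\phi_\infty(x)+O\left(\eta t^{1/4}(1+t^{1/2}|x-1|)^{-2}\right).$$
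Next, \eqref{weyl}, Lemma \ref{bessel} and integration by parts give
$$W_\infty(\ba(x)\bw)\ll U^{-1/2}|x|^{1/4}(1+|x|/U^2)^{-A}.$$
Apply \eqref{weyl} with $g=\bn(-u)\bw$ and with $g=\bw$, and subtract. The kernel is $O(|yx|^{3/8})$, so
$$W_\infty(\ba(y)\bar\bn(u))-W(y)\ll\int|yx|^{3/8}\,|ux|\,|W_\infty(\ba(x)\bw)|\frac{dx}{|x|}\ll|u|U^{11/4}|y|^{3/8}.$$
As $U\leq t^{1/2}$, this is $O(\eta U^{1/2}|y|^{3/8})$. The two approximations show that $|\Psi(\bar\bn(u),s)|=|\Psi(1,s)|+O(\eta U^{1/2}t^{-1/4})$, which proves \eqref{Psilower}.
\end{proof}

For $m$ of the form $1$, $\ell$, $\ell^2$ or $\ell\ell'$, with $\ell\neq\ell'$ in $\mathcal P$, put
$$h_m=\prod_{\ell^j\|m}h_\ell^j,\qquad M(m)=m\prod_{\ell\mid m}(1+\ell^{-1})\,\langle R(h_m)F,F\rangle.$$
Since $h_{\ell'}^{-1}\in K_{\ell'}h_{\ell'}K_{\ell'}$, we have $\langle T_\ell F,T_{\ell'}F\rangle=M(\ell\ell')$. For a fixed $\gamma'$ in \eqref{cosets}, the number of $\gamma$ in \eqref{cosets} with $\gamma'^{-1}\gamma\in K_\ell h_\ell^jK_\ell$, up to a scalar, is $1$, $\ell-1$, $\ell^2$ for $j=0,1,2$. Therefore
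\begin{equation}\label{expand}
\|F^\sharp\|^2=\sum_{\ell\neq\ell'}c_\ell c_{\ell'}M(\ell\ell')+O\Big(\sum_\ell\sum_{j=0}^2|M(\ell^j)|\Big).
\end{equation}

\subsection{Poisson Summation}

Let $\phi'=\omega(h_m)\phi$, and define $\mathcal A=\prod_v\mathcal A_v$ on $\A^2$ by
$$\mathcal A_v(c,d)=\int\phi'_v(x+c/2)\overline{\phi_v(x-c/2)}\,\psi_v(2dx)\,dx.$$
Applying $\omega(g)$ to both $\phi'$ and $\phi$ replaces $\mathcal A(c,d)$ by $\mathcal A((c,d)g)$, as one checks on $\bn(b)$, $\bh(y)$ and $\bw$. Poisson summation in $x$ thus gives
$$\theta_{\phi'}(g)\overline{\theta_\phi(g)}=\sum_{c,d\in\Q}\mathcal A((c,d)g).$$
The non-zero $(c,d)$ form one orbit of $\SL_2(\Q)$, and the stabiliser of $(0,1)$ is $\bn(\Q)$. We unfold this orbit and insert the Fourier expansion of $\Phi$. Everything converges absolutely, by the rapid decay of $\Phi$ and Parseval's formula. The quotient measure is $dc\,dd$ in terms of the bottom row. We obtain
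\begin{equation}\label{unfold}
\langle R(h_m)F,F\rangle=\overline{\mathcal A(0,0)}\,\langle R(h_m)\Phi,\Phi\rangle+\sum_{\nu\in\Q^\times}\prod_vI_v(\nu),
\end{equation}
where
$$I_v(\nu)=\frac1{|\nu|_v}\iint\overline{\mathcal A_v(c,d)}\;W_v(\ba(\nu)gh_{m,v})\,\overline{W_v(\ba(\nu)g)}\,dc\,dd.$$
Here $g\in\SL_2(\Q_v)$ is any matrix with bottom row $(c,d)$. The factors $|\nu|_v^{-1}$ have been inserted by the product formula.

We have $\mathcal A(0,0)=m^{-1/2}\|\phi_\infty\|_2^2$, and $\Phi$ is a Hecke eigenform. So the first term of \eqref{unfold} contributes
$$M_0(m)=\frac{\|\phi_\infty\|_2^2\|\Phi\|^2}{\sqrt m}\prod_{\ell^j\|m}\big(\lambda(\ell^{2j})-\ell^{-1}\lambda(\ell^{2j-2})\big)$$
to $M(m)$. By Lemma \ref{hecke} and $\lambda(\ell^2)=\lambda(\ell)^2-1$,
\begin{equation}\label{mainterms}
M_0(\ell^j)\ll t^\epsilon\quad(0\leq j\leq2),\qquad\sum_{\ell\neq\ell'}|M_0(\ell\ell')|\ll t^\epsilon P.
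\end{equation}

\section{Simplification}

We now compute the local factors in \eqref{unfold}. The finite places produce a Kloosterman sum, and the real place produces an oscillatory integral.

\subsection{The Character Sum}

\begin{lem}\label{finite}
We have
\begin{equation}\label{Mformula}
M(m)=M_0(m)+\frac1{qm}\sum_{n\neq0}\rho_m(n)\,I_\infty\left(\frac n{4qm^2}\right).
\end{equation}
Put $\rho=\rho_1$. For $X\geq1$ the coefficients satisfy
\begin{equation}\label{rhobound}
\sum_{0<|n|\leq X}\big(|\rho(n)|^2+|\rho_m(n)|\big)\ll X(qX)^\epsilon.
\end{equation}
For $m=\ell\ell'$ they also satisfy
\begin{equation}\label{rhoapprox}
\sum_{0<|n|\leq X}\big|\rho_m(n)-\rho(n)\Kl(\overline{4q}n;m)\big|\ll\frac XP(qX)^\epsilon.
\end{equation}
\end{lem}

\begin{proof}
If $\min(\ord_pc,\ord_pd)=i$, then $g\in\bn(\Q_p)\bh(p^{-i})K_p$. The set of such $(c,d)$ has measure $(1-p^{-2})p^{-2i}$.

\emph{Odd primes $p\nmid m$.} Here $\mathcal A_p$ is the characteristic function of $\Z_p^2$. If $p\nmid q$, then
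$$I_p(\nu)=(1-p^{-2})\sum_{i\geq0}\lambda(p^{\ord_p\nu-2i})^2.$$
Suppose that $p\mid q$. On a proportion $1/(p+1)$ of $K_p$ we have $|W_p(\ba(y)\kappa)|=|W_p(\ba(y))|$. On the rest, the Atkin--Lehner relation gives $|W_p(\ba(y)\kappa)|=|W_p(\ba(py))|$. Hence
$$I_p(\nu)=\frac{1-p^{-2}}{p+1}\sum_{0\leq i\leq\ord_p(p\nu)}p^{-i}\leq\frac1p.$$

\emph{The prime $2$.} Here $\mathcal A_2(c,d)=\psi_2(cd)=\pm1$ on $\Z_2\times\frac12\Z_2$, and it vanishes elsewhere. Enlarging the domain to $(\frac12\Z_2)^2$ shows that $|I_2(\nu)|$ is at most the appropriate expression above, taken at $4\nu$. Also $\mathcal A_2$ is unchanged when $c$ is multiplied by a unit $u$. Conjugating $g$ by $\ba(u)$, we see that $I_2(\nu)$ depends only on $\ord_2\nu$.

\emph{Primes with $\ell^j\|m$, $j\in\{1,2\}$.} Here $\mathcal A_\ell(c,d)=\ell^{-j/2}\psi_\ell(cd)$ on $\ell^{-j}\Z_\ell\times\Z_\ell$, and it vanishes elsewhere. Put $c'=\ell^jc$, $\nu'=\ell^{2j}\nu$ and $\sigma=\ord_\ell\nu'$. The bottom row of $gh_\ell^j$ is $(c',\ell^{-j}d)$. The two Whittaker functions therefore have absolute values $|W_\ell(\ba(\ell^{\sigma-2i_1}))|$ and $|W_\ell(\ba(\ell^{\sigma-2i_2}))|$, where
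$$i_1=\min(\ord c',\,j+\ord d)\geq0,\qquad i_2=\min(j+\ord c',\,\ord d)\geq0.$$
So $I_\ell(\nu)=0$ if $\sigma<0$, and only $i_1,i_2\leq\sigma/2$ contribute. The set of $(c,d)$ with given $i_1,i_2$ has measure at most $\ell^{j-i_1-i_2}$. By Lemma \ref{hecke},
\begin{equation}\label{ellbound}
\ell^{2j}|I_\ell(\nu)|\leq(\sigma+1)^4\ell^{j/2+7\sigma/32}\ll\ell^{j/2+\sigma/4}.
\end{equation}

If $\sigma\in\{0,1\}$, then only units $c',d$ contribute. Take $g=\bh(1/c)\bw\bn(d/c)$. Then $g\in\bh(1/c)K_\ell$ and $gh_\ell^j\in\bn(-1/(cd))\bh(\ell^j/d)K_\ell$. Hence
\begin{equation}\label{ellexact}
\begin{aligned}
\ell^{2j}I_\ell(\nu)&=\ell^{j/2}\lambda(\ell^\sigma)^2\iint_{(\Z_\ell^\times)^2}\psi_\ell\left(-\frac{c'd+\nu'/(c'd)}{\ell^j}\right)dc'\,dd\\
&=(1-\ell^{-1})\lambda(\ell^\sigma)^2\,\Kl(\nu';\ell^j).
\end{aligned}
\end{equation}
This is $O(1)$. For $\sigma=0$ that is Weil's bound, and for $\sigma=1$ we have $|\Kl(\nu';\ell^j)|\leq\ell^{-1/2}$.

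\emph{The product.} We have shown that only $\nu=n/(4qm^2)$ with $n\in\Z$ occur. So \eqref{Mformula} holds with
$$\rho_m(n)=qm^2\prod_{\ell\mid m}(1+\ell^{-1})\prod_pI_p\left(\frac n{4qm^2}\right).$$
The formulae for $p\nmid m$ give $|\rho(n)|\leq\sum_{d\mid n}\lambda(d)^2$, and the bound for $\rho$ in \eqref{rhobound} follows from Lemma \ref{hecke}.

Recall that $\Kl(b;\ell\ell')=\Kl(b\overline{\ell'}^2;\ell)\Kl(b\overline{\ell}^2;\ell')$. Together with \eqref{ellexact}, this gives
$$\rho_m(n)=\rho(n)\Kl(\overline{4q}n;m)\qquad\text{if }(n,m)=1.$$
In general, let $n_0$ be the part of $n$ coprime to $m$. Both sides of the last identity are then $\ll|\rho(n_0)|\prod_{\ell^j\|m}b_\ell(\ord_\ell n)$, by \eqref{ellbound} and \eqref{ellexact}. Here $b_\ell(\sigma)=1$ for $\sigma\leq1$, and $b_\ell(\sigma)=\ell^{j/2+\sigma/4}$ for $\sigma\geq2$. The sum $\sum_{\sigma\geq1}b_\ell(\sigma)\ell^{-\sigma}$ is $O(1/\ell)$ if $j=1$, and $O(1)$ if $j=2$. Summing first over $n_0$ gives the remaining claims.
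\end{proof}

\subsection{The Integral}

The function $I_\infty$ does not depend on $m$.

\begin{lem}\label{arch}
Put $z=(32\pi t)^{1/2}|\nu|^{1/4}$. For each sign of $\nu$ we can write
$$I_\infty(\nu)=e^{iz}\mathcal V_+(z)+e^{-iz}\mathcal V_-(z),$$
where, for all $j\geq0$,
$$(z\partial_z)^j\mathcal V_\pm(z)\ll z^{-1}(1+z)^{-1/2}(1+z/U)^{-A}.$$
\end{lem}

\begin{proof}
Call a function \emph{small} if it is $O(z^{-1}(1+z)^{-A})$ after any number of applications of $z\partial_z$. A small function stays small when multiplied by $e^{-iz}$, so it can be absorbed into $\mathcal V_+$. Put $b=4\pi|\nu|^{1/2}$, so that $z^2=8bt$, and put $\mathcal B=\mathcal B_{\mathrm{sgn}\,\nu}$.

Take $g=\bh(1/c)\bw\bn(d/c)$. By \eqref{weyl},
$$W_\infty(\ba(\nu)g)=\frac{2|\nu|^{1/4}}{|c|^{1/2}}\int_0^\infty\mathcal B\left(\frac{b\xi}{|c|}\right)e\left(\frac{d}{c}\,\xi^2\right)W(\xi^2)\frac{d\xi}{\xi^{1/2}}.$$
Square this, calling the variables $\xi_1,\xi_2$. By Fourier inversion, the integral over $d$ in $I_\infty$ equals $\frac12\overline{\phi_\infty(x+c/2)}\phi_\infty(x-c/2)$ with $x=(\xi_1^2-\xi_2^2)/(2c)$. We use $x$ and $\xi=(\xi_1+\xi_2)/2$ as new variables. Then $\xi_{1,2}=\xi\pm cx/(2\xi)$ and $d\xi_1d\xi_2=|c|\xi^{-1}d\xi\,dx$. The result is
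\begin{equation}\label{triple}
I_\infty(\nu)=\frac1b\iiint\mathcal B\left(\frac{b\xi_1}{|c|}\right)\mathcal B\left(\frac{b\xi_2}{|c|}\right)H(\xi,x,c)\,e^{-itc}\,d\xi\,dx\,dc,
\end{equation}
where
$$H=\frac{8\pi Ut^{1/2}}{\xi\sqrt{\xi_1\xi_2}}\,V(U(\xi_1-1))V(U(\xi_2-1))\prod_\pm V\big(t^{1/2}(x-1\pm c/2)\big).$$
The function $H$ is real and even in $c$. It is supported in $|\xi-1|\leq1/(2U)$ and $|x-1|,|c|\leq t^{-1/2}$. Since $U\leq t^{1/2}$,
\begin{equation}\label{Hbound}
\partial_\xi^{j_1}\partial_x^{j_2}\partial_c^{j_3}H\ll Ut^{1/2}\cdot U^{j_1}t^{(j_2+j_3)/2}.
\end{equation}
For $\nu>0$ and either sign of $c$, Lemma \ref{bessel} writes the product of the two kernels as
\begin{equation}\label{split}
2\Re\left[e^{ibx/\xi}\,\Omega\Big(\frac c{b\xi_1}\Big)\Omega\Big(\frac{-c}{b\xi_2}\Big)\right]
+2\Re\left[ie^{2ib\xi/|c|}\,\Omega\Big(\frac{|c|}{b\xi_1}\Big)\Omega\Big(\frac{|c|}{b\xi_2}\Big)\right].
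\end{equation}

\emph{The first term of \eqref{split}.} This term is smooth across $c=0$, and we claim that its contribution is small. Each application of $z\partial_z=2b\partial_b$ preserves its shape and costs a factor $O(1+b)$.

If $b\leq t^{-1/2}$, split the $c$-integral smoothly into a piece $|c|\ll C=b$ and dyadic pieces $|c|\asymp C$ with $b\leq C\ll t^{-1/2}$. On each piece a derivative in $c$ costs $O(1/C)$. Integration by parts bounds the total by
$$\frac1b\sum_CC(C/b)^{-1/2}(1+tC)^{-A-1}\ll(bt)^{-1/2}(1+bt)^{-A}.$$
If $t^{-1/2}\leq b\leq t$, each integration by parts in $c$ saves $t^{1/2}$, and $z\ll t$. If $b\geq t$, each integration by parts in $x$ saves $bt^{-1/2}\geq b^{1/2}$, and $z\ll b$. This proves the claim.

For $\nu<0$ the product of the kernels is $\Omega_-(c/(b\xi_1))\Omega_-(c/(b\xi_2))$. The same argument applies, with the exponential decay of $\Omega_-$ used for $b\geq t$. So $I_\infty(\nu)$ is small in this case.

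\emph{The second term of \eqref{split}.} Fold the integral to $c>0$ and put $c=uz/(2t)$. The contribution to \eqref{triple} becomes
$$\frac8z\,\Re\sum_\pm\int_0^\infty e^{iz(1/u\pm u)/2}\,\mathcal G(u,z)\,du,$$
where
$$\mathcal G(u,z)=i\iint e^{iz(\xi-1)/(2u)}\,\Omega\Big(\frac{4u}{z\xi_1}\Big)\Omega\Big(\frac{4u}{z\xi_2}\Big)H\Big(\xi,x,\frac{uz}{2t}\Big)d\xi\,dx.$$
The operator $c\partial_c$ preserves \eqref{Hbound}. Applying $u\partial_u$ or $z\partial_z$ to the exponential costs $O(z/(uU))$, and each integration by parts in $\xi$ saves $z/(uU)$. Thus
$$(u\partial_u)^i(z\partial_z)^j\mathcal G\ll(1+u/z)^{-1/2}\big(1+z/(uU)\big)^{-A}.$$

Take a smooth dyadic partition in $u$, with one member supported in $[1/2,2]$ and equal to $1$ near $u=1$. The only stationary point is $u=1$, for the sign $+$. On every other piece $u\asymp u_0$, the derivative of the phase with respect to $\log u$ has size $z(u_0+1/u_0)$. Such a piece, and each of its derivatives under $z\partial_z$, is
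$$\ll z^{-1}(zu_0)^{1/2}(1+zu_0+z/u_0)^{-A}.$$
The sum of these pieces is small. The stationary piece has the required form, trivially for $z\leq1$ and by Lemma \ref{phase}(2) for $z\geq1$.
\end{proof}

\section{Conclusion of the Proof}

In \eqref{Mformula}, the range $z\asymp Z$ corresponds to $|n|\asymp qm^2Z^4/t^2$. By Lemma \ref{arch} and \eqref{rhobound},
$$M(m)-M_0(m)\ll t^\epsilon mU^{5/2}t^{-2}.$$
We use this for the error term of \eqref{expand}. For $m=\ell\ell'$ we replace $\rho_m(n)$ by $\rho(n)\Kl(\overline{4q}n;m)$, which costs $O(t^\epsilon PU^{5/2}t^{-2})$ for each $m$ by \eqref{rhoapprox}. With \eqref{mainterms} we arrive at
\begin{equation}\label{reduced}
\|F^\sharp\|^2\ll t^\epsilon\left(P+\frac{U^{5/2}P^3}{t^2}\right)+|\mathcal S|,
\end{equation}
where
$$\mathcal S=\frac1{qP^2}\sum_{n\neq0}\rho(n)\sum_mx_m\Kl(\overline{4q}n;m)\,I_\infty\left(\frac n{4qm^2}\right).$$
From here on $m=\ell\ell'$ runs over the products of two distinct primes of $\mathcal P$, and $x_m=c_\ell c_{\ell'}P^2/m$. We only use that $|x_m|\leq1$.

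\subsection{The Bilinear Form}

The next lemma is a variant of the large sieve estimate of Dasgupta, Leung and Young \cite{DLY}, and the proof follows their steps. We give it in full because the analytic twist is different.

\begin{lem}\label{bilinear}
Let $a=\pm4q$, $1\leq Y\leq t$ and $\beta>0$, with $|\log\beta|\ll\log t$. Let $G(y)=g(y)\exp(\pm iYy^{1/4})$, where $g$ is supported in $[1/16,16]$ and $g^{(j)}\ll1$. Put
$$\Sigma=\sum_{n\geq1}\Big|\sum_mx_m\Kl(\bar an;m)\,G\Big(\frac n{\beta m^2}\Big)\Big|^2.$$
Then
$$\Sigma\ll t^\epsilon\left(\beta P^6+P^5Y^{1/2}+P^4\Big(\frac{qY^3}\beta\Big)^{1/2}+P^6\Big(\frac\beta{qY}\Big)^{1/2}\right).$$
\end{lem}

\begin{proof}
By conjugation we may take the sign in $G$ to be $+$. Open the square and write $\Sigma=\sum x_m\overline{x_{m'}}\,D(m,m')$. By Weil's bound, the terms $m=m'$ contribute $O(\beta P^6)$. For $m\neq m'$, Poisson summation modulo $mm'$ gives
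$$D(m,m')=\beta\sum_{r\in\Z}\mathcal C(r)\,\mathcal J\Big(2\pi\beta r,\log\frac{m'}m\Big),$$
where
$$\mathcal C(r)=\sum_{n\bmod mm'}\Kl(\bar an;m)\Kl(\bar an;m')\,e\Big(\frac{nr}{mm'}\Big),$$
$$\mathcal J(\alpha,x)=\int G(ye^x)\overline{G(ye^{-x})}e^{-i\alpha y}dy.$$
With $y=u^4$, the integrand is supported in $1/2\leq u\leq2$, $|x|\leq\log16$, and has phase $2Yu\sinh(x/4)-\alpha u^4$. Integration by parts shows that the terms with $|r|>R_0=t^\epsilon Y/\beta$ are negligible. The second derivative test gives $\mathcal J(\alpha,x)\ll|\alpha|^{-1/2}$. Hence, for every $d\geq1$,
\begin{equation}\label{Jsum}
\beta\sum_{\substack{0<|r|\leq R_0\\ d\mid r}}|\mathcal J(2\pi\beta r,x)|\ll\frac{t^\epsilon Y^{1/2}}d.
\end{equation}
Opening the Kloosterman sum shows that, for $(b,c)=1$,
\begin{equation}\label{KlFourier}
\sum_{n\bmod c}\Kl(bn;c)\,e(nr/c)=\begin{cases}c^{1/2}e(-b\bar r/c)&\text{if }(r,c)=1,\\0&\text{otherwise.}\end{cases}
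\end{equation}

\emph{Case I: $m=\ell\ell_1$ and $m'=\ell\ell_2$ with $\ell_1\neq\ell_2$.} The product of the Kloosterman sums has period $\ell\ell_1\ell_2$, so $\mathcal C(r)=0$ unless $\ell\mid r$. We use \eqref{KlFourier} modulo $\ell_1$ and $\ell_2$, and Weil's bound term by term modulo $\ell$. This gives $\mathcal C(0)=0$ and $\mathcal C(r)\ll P^3$. By \eqref{Jsum} with $d=\ell$ we get $D(m,m')\ll t^\epsilon P^2Y^{1/2}$. There are $O(P^3)$ such pairs, so they contribute $O(t^\epsilon P^5Y^{1/2})$.

\emph{Case II: $(m,m')=1$.} Now $\mathcal C(r)=0$ unless $(r,mm')=1$. In that case \eqref{KlFourier} and reciprocity give
$$\frac{\mathcal C(r)}{\sqrt{mm'}}=e\left(-\frac{m'\overline{ar}}m-\frac{m\overline{ar}}{m'}\right)
=e\left(\frac{m'\overline m+m\overline{m'}}{ar}\right)e\left(-\frac{m'/m+m/m'}{ar}\right).$$
Put $\mathcal J_r(x)=e(-2\cosh(x)/(ar))\,\mathcal J(2\pi\beta r,x)$. Up to a negligible error, $D(m,m')$ equals
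$$D^*(m,m')=\beta\sqrt{mm'}\sum_{\substack{0<|r|\leq R_0\\(r,mm')=1}}e\left(\frac{m'\overline m+m\overline{m'}}{ar}\right)\mathcal J_r\Big(\log\frac{m'}m\Big).$$
This expression makes sense for all pairs $m,m'$, and it is $O(t^\epsilon P^2Y^{1/2})$ by \eqref{Jsum}. We may therefore include the $O(P^3)$ pairs with a common factor, and we obtain
\begin{equation}\label{Sigmastar}
\Sigma=\sum_{m,m'}x_m\overline{x_{m'}}\,D^*(m,m')+O\big(\beta P^6+t^\epsilon P^5Y^{1/2}\big).
\end{equation}

\emph{Separation of variables.} Write $\mathcal J_r(x)=\int\widehat{\mathcal J}_r(w)e^{iwx}dw$. Then $\widehat{\mathcal J}_r(w)$ is an integral in $(u,x)$ over a fixed compact set. Its amplitude has bounded derivatives, and its phase is
$$\varphi=2Yu\sinh(x/4)-\alpha u^4-wx,\qquad\alpha=2\pi\beta r.$$
At any point with $\varphi_u=0$ we have $2\alpha u^3=Y\sinh(x/4)$, and so
$$\varphi_{uu}\varphi_{xx}-\varphi_{ux}^2=-\tfrac14Y^2\big(3\sinh^2(x/4)+\cosh^2(x/4)\big).$$
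Thus all critical points are non-degenerate. If $|w|/Y$ is large we integrate by parts in $x$. Otherwise, if $|\alpha|/Y$ is large we integrate by parts in $u$. In the remaining compact range of $(\alpha/Y,w/Y)$ we apply Lemma \ref{phase}(1). In all cases
$$\widehat{\mathcal J}_r(w)\ll Y^{-1}(1+|w|/Y)^{-A}.$$

Next let $c=|ar|$, and let $c_*$ be the powerful part of $c$. For $(y,c)=1$ expand
$$e\left(\frac{y+\bar y}{ar}\right)=\sum_{\chi\bmod c}\gamma_r(\chi)\chi(y).$$
The coefficient $\gamma_r(\chi)$ is a twisted Kloosterman sum divided by the number of characters. We use Weil's bound at the primes dividing $c$ exactly once, and the trivial bound modulo $c_*$. This gives $\gamma_r(\chi)\ll c^{\epsilon-1/2}c_*^{1/2}$. The last factor is harmless on average, because
$$\sum_{r\geq1}(4qr)_*^{1/2}\,r^{-1-\epsilon}\ll q^\epsilon.$$
Indeed, the Euler factors are $O(1)$ at $p\mid2q$ and $1+O(p^{-1-\epsilon})$ elsewhere.

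The sum in \eqref{Sigmastar} now equals
$$\beta\sum_{0<|r|\leq R_0}\ \sum_{\chi\bmod|ar|}\gamma_r(\chi)\int\widehat{\mathcal J}_r(w)\Big|\sum_mx_m\sqrt m\,\bar\chi(m)m^{-iw}\Big|^2dw.$$
We have $\sum_mm|x_m|^2\ll P^4$. By Lemma \ref{sieve}, the sum is
$$\ll t^\epsilon\beta P^4\sum_{1\leq r\leq R_0}\frac{(4qr)_*^{1/2}}{(qr)^{1/2}}\left(qr+\frac{P^2}Y\right)
\ll t^\epsilon\beta P^4\left(q^{1/2}R_0^{3/2}+\frac{P^2R_0^{1/2}}{q^{1/2}Y}\right).$$
Inserting the value of $R_0$ gives the last two terms of the lemma.
\end{proof}

\subsection{The Final Estimate}

Split $\mathcal S$ according to the sign of $n$, insert Lemma \ref{arch}, and take a smooth dyadic partition $Z/2\leq z\leq2Z$. The range $Z>Ut^\epsilon$ is negligible. Since $|n|\geq1$, only $O(\log t)$ values of $Z$ remain. For each of them put
$$\beta=\frac{4qZ^4}{(32\pi t)^2},\qquad Y=\max(1,Z).$$
Then $z=Z(|n|/(\beta m^2))^{1/4}$. Each piece of $I_\infty$ has the form $Z^{-1}Y^{-1/2}G(|n|/(\beta m^2))$ with $G$ as in Lemma \ref{bilinear}. When $Z<1$, the bounded discrepancy in the phase is absorbed into $g$.

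By Cauchy's inequality and \eqref{rhobound}, the corresponding piece $\mathcal S_Z$ of $\mathcal S$ satisfies
$$|\mathcal S_Z|^2\ll t^\epsilon\frac{\beta P^4}{q^2P^4Z^2Y}\,\Sigma.$$
We apply Lemma \ref{bilinear}, with $\beta\asymp qZ^4/t^2$. Every term then contains a non-negative power of $Z$, so we may replace $Z$ by $Y$. This gives
$$|\mathcal S_Z|^2\ll t^\epsilon\left(\frac{Y^5P^6}{t^4}+\frac{Y^{1/2}P^4}{qt}\Big(1+\frac{YP}t+\frac{Y^2P^2}{t^2}\Big)\right).$$
We have $Y\leq Ut^\epsilon$ and $UP\leq t$. So \eqref{reduced} yields
$$\|F^\sharp\|^2\ll t^\epsilon\left(P+\frac{U^{5/2}P^3}{t^2}+\frac{U^{1/4}P^2}{(qt)^{1/2}}\right).$$
Inserting this into Lemma \ref{lower} proves Theorem \ref{thm2}, and hence Theorem \ref{thm1}. \qed

\medskip
\noindent\emph{Remark.} The only loss against $(qt)^{1/2+\epsilon}$ comes from the off-diagonal terms of Lemma \ref{bilinear}. Suppose one had the optimal large sieve bound $\Sigma\ll t^\epsilon(\beta P^6+P^4)$ for $Y\leq t^\epsilon$. Then the choice $U=1$, $P=t$ would give $L(1/2+it,\sym f)\ll(qt)^{1/2+\epsilon}$ for all $q$ and $t\geq1$. We do not know how to prove this bound for $\Sigma$.

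\end{document}
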